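\documentclass[11pt]{article}

\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{microtype}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage[hidelinks]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\normal}[1]{\langle\!\langle #1\rangle\!\rangle}
\newcommand{\eps}{\varepsilon}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cP}{\mathcal P}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}

\title{One-Relator Groups and Reducible Presentations\\ in Linnell's Class}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that every one-relator group is built from free groups by directed unions and extensions with cyclic quotient, and so lies in Linnell's class $\cC$. This strengthens Son's theorem that one-relator groups are sofic. It also shows that every countable one-relator group has the Haagerup property and that its full $C^*$-algebra has the lifting property; the latter answers a question of Fournier-Facio and Willett. The result extends to finite reducible presentations and to a large class of one-relator products. The proof passes repeatedly to finite pieces of abelian covers. Such a step may multiply relators without shortening any of them. We show by transfinite induction that the process nevertheless terminates.
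\end{abstract}

\section{Introduction}

Soficity passes to directed unions and to extensions with amenable quotient \cite{ElekSzabo2006}. So do the Haagerup property \cite{CCJJV2001} and, for countable groups, the lifting property of the full group $C^*$-algebra \cite{FFW2026}. Free groups have all three. Hence so does every countable group in Linnell's class $\cC$, the smallest class that contains the free groups and is closed under directed unions and extensions with elementary amenable quotient \cite{Linnell1993}.

One-relator groups are usually studied through the Magnus hierarchy; see the survey \cite{LintonNybergBrodda2025}. The edge groups of that hierarchy are generally nonabelian free groups, so the permanence results above do not apply to it. Several families are nevertheless known to lie in $\cC$. One-relator groups with torsion or with negative immersions are virtually free-by-cyclic by Kielak--Linton \cite{KielakLinton2024}, and a recent preprint extends this to all hyperbolic one-relator groups \cite{OpenAI2026}. The residually rationally solvable ones are free-by-solvable by Linton \cite{Linton2024}. Further examples were treated individually, for soficity in \cite{BannonNoblett2010,Berlai2025} and for the lifting property in \cite{FFW2026}. Son \cite{Son2026} proved that every one-relator group is sofic, using the measured edge cutting of Poulin--Wr\'obel \cite{PoulinWrobel2026}. That argument discards a small proportion of the relators and yields an approximation. We prove an exact structure theorem.

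Let $\cC_0\subseteq\cC$ be the smallest class that contains the free groups and is closed under directed unions and extensions with cyclic quotient.

\begin{theorem}\label{thm:main}
Every one-relator group belongs to $\cC_0$. If the group is torsion-free, only extensions with infinite cyclic quotient are needed.
\end{theorem}

\begin{corollary}\label{cor:main}
Let $G$ be a countable one-relator group.
\begin{enumerate}
\item[(a)] $G$ is sofic.
\item[(b)] $G$ has the Haagerup property.
\item[(c)] The full $C^*$-algebra $C^*(G)$ has the lifting property.
\item[(d)] If $G$ is torsion-free, it is a Lewin group: for every division ring $E$, every crossed product $E*G$ has a Hughes-free division ring of fractions, and this ring is universal.
\end{enumerate}
\end{corollary}

Part (a) is Son's theorem, now proved without measure theory. Part (b) answers a question from \cite[Chapter~7]{CCJJV2001}, and part (c) answers \cite[Question~1.4]{FFW2026}. In part (d), existence was known for group algebras over fields of characteristic zero \cite{JaikinLopez2020}.

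Theorem~\ref{thm:main} comes from a statement about chains of subgroups. For a finitely generated group $H$, let $D(H)$ be the intersection of the kernels of all homomorphisms $H\to\Z$. A \emph{derived chain} in $G$ is an infinite sequence $H_0,H_1,\ldots$ of finitely generated subgroups with $H_{i+1}\le D(H_i)$ for all $i$. We prove that \emph{every derived chain in a one-relator group has a term that is a free product of cyclic groups}.

A group is locally indicable exactly when it has no constant nontrivial derived chain. We call it \emph{well indicable} if every derived chain has trivial intersection. Examples include all residually poly-(torsion-free abelian) groups. We call a class of groups \emph{closed} if it contains the trivial group and is closed under isomorphisms, subgroups, free products, directed unions, and extensions with infinite cyclic quotient. The sofic groups form a closed class, as do the groups whose countable subgroups have the Haagerup property.

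\begin{theorem}\label{thm:product}
Let $w=a_1b_1\cdots a_kb_k\in A*B$, where $k\ge1$, $a_i\in A\setminus\{1\}$ and $b_i\in B\setminus\{1\}$.
\begin{enumerate}
\item[(a)] If $A$ and $B$ are well indicable and $w$ is not a proper power, then $(A*B)/\normal{w}$ is well indicable.
\item[(b)] Suppose there are homomorphisms $A\to\bar A$ and $B\to\bar B$ to well indicable groups which kill no $a_i$ or $b_i$, and that the image of $w$ in $\bar A*\bar B$ is not a proper power. Then for every $m\ge1$ the group $(A*B)/\normal{w^m}$ belongs to every closed class containing $A$, $B$ and $\Z/m\Z$.
\end{enumerate}
\end{theorem}

The factors in part (b) may have torsion. This lets us iterate with proper powers at every stage. The terminology in the next statement is fixed in Section~\ref{sec:prelim}.

\begin{theorem}\label{thm:reducible}
Let $\langle S\mid r_1,\ldots,r_n\rangle$ be reducible without proper powers, and let $m_1,\ldots,m_n\ge1$. Assume that $r_j$ is reduced whenever $m_i>1$ for some $i<j$. Then the conclusions of Theorem~\ref{thm:main} hold for
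\[
 \langle S\mid r_1^{m_1},\ldots,r_n^{m_n}\rangle.
\]
\end{theorem}

The assumption is vacuous when $m_1=\cdots=m_{n-1}=1$. For finite presentations, this is the case in which Son proves soficity \cite[Theorems~1.2 and~1.3]{Son2026}.

The proof uses infinite cyclic covers, as in Magnus's method and Howie's towers \cite{Howie1981,Howie1982}. Like Poulin--Wr\'obel and Linton, we exploit the fact that the relator is embedded in a cover with orderable deck group. If the lift of a relator to a cyclic cover crosses two lifts of its distinguished edge, the relator has become shorter and induction applies. The difficulty lies in the relators that lift unchanged. They are multiplied, and they may prevent a homomorphism on one vertex group from extending over its neighbours. The new step is to show that all these relators can be shortened by a well-founded process. An abelian cover of the underlying graph arranges them in finitely many levels. At the top level, each vertex group either has smaller ordinal rank or can be replaced by a subgroup of $\Z$.

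Section~\ref{sec:criterion} translates statements about derived chains into membership in $\cC_0$. Section~\ref{sec:diagrams} contains the termination argument. Section~\ref{sec:covers} treats covers of relative two-complexes, and Section~\ref{sec:one-step} uses both to attach a single relator. The theorems are deduced in Sections~\ref{sec:main-proof} and~\ref{sec:reducible}. Section~\ref{sec:limits} describes the limits of the method. In particular, we do not decide whether every one-relator group is residually amenable.

\section{Preliminaries}\label{sec:prelim}

Complexes are CW complexes and need not be connected. A complex \emph{lies in} a class $\cP$ if the fundamental group of each component belongs to $\cP$. A map is \emph{$\pi_1$-injective} if it is injective on fundamental groups at every base point. Paths are composed from left to right.

For a group $Q$, a \emph{$Q$-cover} is a covering space, possibly disconnected, with a left action of $Q$ by deck transformations that is simply transitive on each fibre. Such covers pull back along maps. Over a connected complex a $Q$-cover is described by a \emph{holonomy} homomorphism from the fundamental group to $Q$, defined up to conjugacy. Every subgroup of $\Z^r$ is free abelian of finite rank. Therefore, if $\cP$ is closed and some $\Z^r$-cover of $Y$ lies in $\cP$, then $Y$ lies in $\cP$.

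\subsection*{One-relator products and reducible presentations}

Besides the Kurosh subgroup theorem, we need two classical results. Locally indicable groups are left-orderable \cite{BurnsHale1972}. The second is due to Howie \cite[Theorem~4.2 and Corollary~3.4]{Howie1982}; see also \cite[Section~2]{PoulinWrobel2026}.

\begin{theorem}[Howie]\label{thm:howie}
Let $A$ and $B$ be locally indicable. Suppose that $w=a_1b_1\cdots a_kb_k\in A*B$ has nontrivial syllables and is not a proper power. Then $Q=(A*B)/\normal{w}$ is locally indicable, and no nonempty proper block of consecutive syllables of $w$ is trivial in $Q$.
\end{theorem}

Let $S_j=S_0\sqcup\{t_1,\ldots,t_j\}$, let $r_j\in F(S_j)$, and put
\[
 \Lambda_j=\langle S_j\mid r_1,\ldots,r_j\rangle\qquad(0\le j\le n).
\]
The presentation $\langle S_n\mid r_1,\ldots,r_n\rangle$ is \emph{reducible without proper powers} if, for each $j\ge1$, the image of $r_j$ in $\Lambda_{j-1}*\langle t_j\rangle$ is neither conjugate into $\Lambda_{j-1}$ nor a proper power. Every finite presentation that is reducible without proper powers in the sense of \cite{Son2026} can be ordered in this way. We call $r_j$ \emph{reduced} if $r_j=t_j^{\pm1}$, or if
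\[
 r_j=u_1t_j^{n_1}\cdots u_kt_j^{n_k}
\]
with every $n_i\ne0$ and every $u_i\in F(S_{j-1})$ nontrivial in $\Lambda_{j-1}$.

\section{A chain criterion}\label{sec:criterion}

Let $\cW$ be the class of well indicable groups. Let $\cV$ be the class of groups in which every derived chain has a term that is a free product of cyclic groups; the trivial group counts as such a product. By Kurosh's theorem, all later terms are then free products of cyclic groups as well.

\begin{lemma}\label{lem:criterion}
Every $G\in\cV$ belongs to $\cC_0$. If $G$ is torsion-free, only infinite cyclic quotients are needed.
\end{lemma}

\begin{proof}
Suppose $G\notin\cC_0$. As $\cC_0$ is closed under directed unions, some finitely generated $H_0\le G$ is not in $\cC_0$. Since $H_0/D(H_0)$ is free abelian of finite rank, $D(H_0)\notin\cC_0$. Repeating, we obtain a derived chain with no term in $\cC_0$. But a finitely generated free product of cyclic groups is in $\cC_0$, because its map to the direct product of the finite factors has free kernel. This contradicts $G\in\cV$. If $G$ is torsion-free, the relevant free products are free groups, and the same argument applies to the class defined using only infinite cyclic quotients.
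\end{proof}

Every homomorphism $f$ satisfies $f(D(H))\le D(f(H))$, so the image of a derived chain is a derived chain. In particular, residually well indicable groups are well indicable. Poly-(torsion-free abelian) groups are well indicable, since a derived chain descends at least one step of the series each time.

\begin{lemma}\label{lem:closed}
The classes $\cV$ and $\cW$ are closed.
\end{lemma}

\begin{proof}
Closure under subgroups is clear. A derived chain in a directed union lies in one member of the union. If $G/N\cong\Z$, a derived chain in $G$ lies in $N$ from its second term on. It remains to consider a derived chain $(H_i)$ in $A*B$.

Suppose $A,B\in\cV$. For large $i$, the projections of $H_i$ to $A$ and to $B$ are free products of cyclic groups. The intersection of $H_i$ with a conjugate of a factor embeds in the corresponding projection. By Kurosh's theorem, $H_i$ is a free product of cyclic groups.

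Suppose $A,B\in\cW$, and put $I=\bigcap_iH_i$. Then $I$ projects trivially to $A\times B$, so it acts freely on the Bass--Serre tree $T$. If $I\ne1$, the graph $I\backslash T$ contains an embedded circuit. Lift it to a path $f_1\cdots f_n$ from a vertex $x$ to $gx$, where $g\in I$. Since $A*B$ acts freely on edges, for each $j>1$ at most one element carries $f_1$ to $f_j$, and that element is not in $I$. So for large $i$ the path contains exactly one edge of the orbit $H_if_1$. The signed number of edges of this orbit on the path from $x$ to $hx$ defines a homomorphism $H_i\to\Z$, which is $\pm1$ on $g$. This contradicts $g\in H_{i+1}\le D(H_i)$.
\end{proof}

The next fact is not needed for the main theorem. It shows that the groups in Theorem~\ref{thm:product}(a) are sofic with no further assumption on the factors.

\begin{proposition}
Well indicable groups are sofic.
\end{proposition}

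\begin{proof}
Let $R(G)$ be the intersection of the kernels of all homomorphisms from $G$ to sofic groups. The group $G/R(G)$ is sofic, since it embeds in a product of sofic groups \cite{ElekSzabo2006}.

If $g\in R(G)$, then $g\in R(H)$ for some finitely generated $H\le G$. Otherwise $g$ would survive in a sofic quotient of each finitely generated subgroup containing it, and hence in an ultraproduct of these quotients, which is sofic. Moreover $R(H)\le R(D(H))$, because $H/R(D(H))$ is sofic-by-abelian. Alternating these two facts gives a derived chain whose terms all contain $g$. So $R(G)=1$ when $G$ is well indicable.
\end{proof}

\section{Resolution of diagrams}\label{sec:diagrams}

An element of a group $A$ is \emph{well-founded} if it lies in the intersection of no derived chain in $A$. Such an element is nontrivial. It remains well-founded after conjugation, and in every subgroup containing it. An element is well-founded as soon as its image under some homomorphism is.

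\subsection*{Ranks}

Consider pairs $(A,M)$, where $A$ is finitely generated and $M$ is a finite set of well-founded elements of $A$. For a homomorphism $\phi:A\to\Z$, a \emph{$\phi$-descendant} of $(A,M)$ is a pair $(K,M')$ in which $K\le\ker\phi$ is finitely generated and $M'\subseteq K$ is a finite set of $A$-conjugates of elements of $M$.

We define ordinal ranks recursively. The pair $(A,M)$ has rank $0$ if and only if $M=\varnothing$. For $\alpha>0$, it has rank at most $\alpha$ if there is $\phi$ such that every $\phi$-descendant has rank less than $\alpha$. If $A\le\Z$, the inclusion shows that the rank is at most $1$.

\begin{lemma}\label{lem:rank}
Every such pair has a rank.
\end{lemma}

\begin{proof}
If a pair has no rank, then for every $\phi$ it has a $\phi$-descendant with no rank. Suppose $(A_0,M_0)$ has no rank, and apply this successively to the restrictions of the members of a basis of $\operatorname{Hom}(A_0,\Z)$. We obtain a pair $(A_1,M_1)$ with no rank such that $A_1\le D(A_0)$ and $M_1$ consists of $A_0$-conjugates of elements of $M_0$. Continue to obtain $(A_n,M_n)$ for all $n$.

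The sets $M_n$ are finite and nonempty. By K\"onig's lemma there are $y_n\in M_n$ and $g_n\in A_n$ with $y_{n+1}=g_ny_ng_n^{-1}$. Put $c_n=g_{n-1}\cdots g_0$ and $H_n=c_n^{-1}A_nc_n$. Then $y_0\in H_n$. Since $g_n$ normalizes $D(A_n)$,
\[
 H_{n+1}\le c_n^{-1}g_n^{-1}D(A_n)g_nc_n=D(H_n).
\]
So $y_0$ is not well-founded, a contradiction.
\end{proof}

\subsection*{Diagrams and moves}

A \emph{diagram} $\cD$ consists of the following data.
\begin{itemize}
\item A finite set of vertices $v$, each with a finitely generated group $A_v$.
\item A finite set of \emph{links}, each with one or two \emph{ends}. Every end $h$ is attached to a vertex $v(h)$.
\item For each end $h$, a pair $(y_h,z_h)$ of elements of $A_{v(h)}$, with $y_h$ well-founded.
\end{itemize}
The two-ended links are the edges of a graph $\Gamma(\cD)$ on the vertex set; loops and multiple edges are allowed. The \emph{rank} of a vertex $v$ is the rank of $(A_v,\{y_h:v(h)=v\})$. The rank of $\cD$ is the largest rank of a vertex, or $0$ if there are no vertices.

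A diagram \emph{over} $\cD$ is a diagram $\cD'$ with a map to $\cD$ that takes vertices to vertices and links to links, is bijective on the ends of each link, and respects attachments. We require two further conditions. If $v'$ maps to $v$, then $A_{v'}\le A_v$. If $h'$ maps to $h$, then
\[
 (y_{h'},z_{h'})=(gy_hg^{-1},gz_hg^{-1})\quad\text{for some }g\in A_{v(h)}.
\]
The map need not be injective or surjective. A diagram over $\cD'$ is also a diagram over $\cD$.

A family of homomorphisms $\psi_v:A_v\to\Z$ is \emph{balanced} if
\[
 \psi_{v(h^-)}(z_{h^-})+\psi_{v(h^+)}(z_{h^+})=0
\]
for every link with two ends $h^-,h^+$. We use two kinds of move.
\begin{itemize}
\item The successors of $\cD$ under the \emph{graph move} are the diagrams $\cD'$ over $\cD$ for which $H_1(\Gamma(\cD');\Z)\to H_1(\Gamma(\cD);\Z)$ is zero.
\item The successors under the \emph{vertex move} of a balanced family $(\psi_v)$ are the diagrams $\cD'$ over $\cD$ such that $A_{v'}\le\ker\psi_v$ whenever $v'$ maps to $v$.
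\end{itemize}
After the graph move, every $1$-cochain on $\Gamma(\cD)$ with values in an abelian group pulls back to a coboundary.

The \emph{resolvable} diagrams form the smallest class that contains the diagrams without links, and contains $\cD$ whenever it contains all successors of $\cD$ under some move. Statements about resolvable diagrams can therefore be proved by induction over this definition.

\begin{lemma}\label{lem:cyclic}
Suppose that every end $h$ of $\cD$ satisfies $A_{v(h)}\le\Z$ and $z_h\ne0$. Then $\cD$ is resolvable.
\end{lemma}

\begin{proof}
Make the graph move. On any successor, the $\Q^\times$-valued cochain $-z_{h^-}/z_{h^+}$ is a coboundary. After clearing denominators, we get nonzero integers $\lambda_v$ with
\[
 \lambda_{v(h^-)}z_{h^-}+\lambda_{v(h^+)}z_{h^+}=0
\]
on every two-ended link. Take $\psi_v$ to be multiplication by $\lambda_v$ at vertices carrying an end, and zero elsewhere. This family is balanced and kills no $y_h$. So the successors under its vertex move have no links.
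\end{proof}

\begin{proposition}\label{prop:resolve}
Every diagram is resolvable.
\end{proposition}

\begin{proof}
We induct on the rank. A diagram of rank $0$ has no links. Let $\cD_0$ have rank $\alpha\ge1$, and assume the result for smaller ranks. For each vertex $v$, choose $\phi_v:A_v\to\Z$ all of whose descendants have rank less than $\alpha$. A vertex $v'$ of a diagram over $\cD_0$ inherits the restriction $\phi_{v'}$ of the homomorphism at its image. By the choice of the $\phi_v$,
\begin{equation}\label{eq:drop}
 \phi_{v'}=0\quad\Longrightarrow\quad v'\text{ has rank less than }\alpha.
\end{equation}
For an end $h$ of such a diagram, put $\delta(h)=0$ if $\phi_{v(h)}(z_h)\ne0$, and $\delta(h)=1$ otherwise. This number depends only on the image of $h$ in $\cD_0$.

Call a diagram over $\cD_0$ \emph{$N$-graded} if it is equipped with an integer \emph{level} $\nu$ on vertices and links such that every link $e$ satisfies $1\le\nu(e)\le N$ and
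\begin{equation}\label{eq:level}
 \nu(v(h))=\nu(e)+\delta(h)\qquad\text{for each end $h$ of $e$}.
\end{equation}
Levels pull back, so a diagram over an $N$-graded diagram is $N$-graded.

On a successor of $\cD_0$ under the graph move, the cochain $\delta(h^+)-\delta(h^-)$ is the coboundary of an integer function $\nu$ on the vertices. Then \eqref{eq:level} defines the levels of the links consistently. After adding a constant, the successor is $N$-graded for some $N$. It thus suffices to prove that every $N$-graded diagram is resolvable. We induct on $N$. A $0$-graded diagram has no links, so let $N\ge1$.

For an $N$-graded diagram $\cD$, define its \emph{top} $T(\cD)$ as follows. Keep only the links of level $N$ and the vertices of levels $N$ and $N+1$. At level $N+1$, keep the groups and the pairs. At a vertex $v$ of level $N$, replace $A_v$ by $\phi_v(A_v)\le\Z$, and give each remaining end $h$ the pair $(\phi_v(z_h),\phi_v(z_h))$. These integers are nonzero, because \eqref{eq:level} gives $\delta(h)=0$. Hence $T(\cD)$ is a diagram. If $\cD'$ is over $\cD$, then $T(\cD')$ is over $T(\cD)$.

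\medskip\noindent
\emph{Claim. If $\cD$ is $N$-graded and $T(\cD)$ is resolvable, then $\cD$ is resolvable.}

\medskip
We induct over the resolvability of $T(\cD)$. If $T(\cD)$ has no links, then $\cD$ is $(N-1)$-graded, and so is resolvable.

Suppose $T(\cD)$ is resolved by the graph move, and make the graph move on $\cD$. The first homology of a subgraph injects into that of the graph. So for each successor $\cD'$, the diagram $T(\cD')$ is a successor of $T(\cD)$. By induction, $\cD'$ is resolvable.

Suppose $T(\cD)$ is resolved by the vertex move of $(\psi_v)$. On $\cD$, define
\[
 \widehat\psi_v=
 \begin{cases}
  \psi_v,&\nu(v)=N+1,\\
  \psi_v\circ\phi_v,&\nu(v)=N,\\
  0,&\text{otherwise}.
 \end{cases}
\]
This family is balanced on links of level $N$, because $(\psi_v)$ is. Now let $h$ be an end of a link of lower level. Either $\nu(v(h))<N$, or $\nu(v(h))=N$ and $\delta(h)=1$. In both cases $\widehat\psi_{v(h)}(z_h)=0$. So $(\widehat\psi_v)$ is balanced. For each successor $\cD'$ under its vertex move, $T(\cD')$ is a successor of $T(\cD)$ under $(\psi_v)$. By induction, $\cD'$ is resolvable. This proves the claim.

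\medskip
Now let $\cD$ be any $N$-graded diagram. Every end at a vertex of level $N+1$ has $\delta=1$. Hence the family equal to $\phi_v$ at level $N+1$ and zero elsewhere is balanced. Let $\cD'$ be a successor under its vertex move. By \eqref{eq:drop}, the vertices of $T(\cD')$ at level $N+1$ have rank less than $\alpha$. Those at level $N$ have rank at most $1$.

If $\alpha\ge2$, then $T(\cD')$ has rank less than $\alpha$, so it is resolvable. If $\alpha=1$, the vertices at level $N+1$ carry no ends, and $T(\cD')$ is resolvable by Lemma~\ref{lem:cyclic}. In both cases the claim shows that $\cD'$ is resolvable. Therefore $\cD$ is resolvable.
\end{proof}

\section{Attachments and their covers}\label{sec:covers}

In this section and the next, fix an integer $m\ge1$, a left-orderable group $Q$, and a closed class $\cP$ containing $\Z/m\Z$.

Let $Y=Y'\cup e\cup c$, where $e$ is a $1$-cell and $c$ is a $2$-cell attached along $\gamma^m$. Here $\gamma$ is a loop made of paths in $Y'$ and $\ell\ge1$ crossings of $e$. Suppose that $Y$ is equipped with a $Q$-cover $Y_Q$. Since $Q$ is torsion-free, every lift of $\gamma$ to $Y_Q$ is closed. We call $Y'\subset Y$ an \emph{attachment of length $\ell$} if
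\begin{equation}\label{eq:embedded}
 \text{each lift of $\gamma$ to $Y_Q$ crosses each lift of $e$ at most once.}
\end{equation}
Complexes that map to $Y$ will always carry the pullback of $Y_Q$.

We may slide an endpoint of $e$ along a path in $Y'$. This changes $Y$ by a homotopy equivalence relative to $Y'$, and it preserves both $\ell$ and \eqref{eq:embedded}.

The first lemma is a form of the Freiheitssatz. Its proof is the usual staggering argument; compare \cite{Howie1981,Linton2024}.

\begin{lemma}\label{lem:injective}
Adding a $1$-cell, or making an attachment of length $1$, is $\pi_1$-injective and preserves the property of lying in $\cP$. Every attachment is $\pi_1$-injective.
\end{lemma}

\begin{proof}
The first two operations replace the fundamental group of a component by its free product with $\Z$, with the group of another component, or with $\Z/m\Z$.

For a general attachment, index the lifts of $e$ and $c$ equivariantly as $e_g$ and $c_g$, for $g\in Q$, and fix a left order on $Q$. The root loop of $c_1$ crosses edges $e_{q_1},\ldots,e_{q_\ell}$ with $q_1<\cdots<q_\ell$, once each. The edge of largest index in $c_g$ is then $e_{gq_\ell}$. Given finitely many lifts $c_g$, add them to the preimage $Y'_Q$ of $Y'$ in increasing order of $gq_\ell$, adding their edges as needed. The edge $e_{gq_\ell}$ occurs in no earlier cell. So each step adds a $1$-cell or is an attachment of length $1$. By compactness, $Y'_Q\subset Y_Q$ is $\pi_1$-injective. A loop in $Y'$ that is null-homotopic in $Y$ lifts to a null-homotopic loop in $Y_Q$, so it is null-homotopic in $Y'$.
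\end{proof}

A \emph{family of length $\ell$} over $Y'$ is a complex
\[
 Y=Y'\cup\bigcup_{j\in J}(e_j\cup c_j),
\]
with $J$ countable and with a $Q$-cover, such that each $Y'\cup e_j\cup c_j$ is an attachment of length $\ell$. Adding the pairs $(e_j,c_j)$ one at a time, in any order, gives a sequence of attachments.

In a $\Z$-cover of $Y$, the lifts of the loops $\gamma_j$ are closed. We call $c_j$ \emph{split} if a lift of $\gamma_j$ crosses two different lifts of $e_j$.

\begin{lemma}\label{lem:split}
Assume that attachments of length less than $\ell$ preserve the property of lying in $\cP$. Let $Y$ be a family of length $\ell$ with $J$ finite, and let $\widetilde Y$ be a $\Z$-cover. Let $U\subseteq\widetilde Y$ be the preimage of the union of $Y'$ with the unsplit pairs $(e_j,c_j)$. If $U$ lies in $\cP$, then so does $Y$.
\end{lemma}

\begin{proof}
Let $(e,c)$ be a split pair. Index its lifts by $\Z$ so that $c^{(n)}$ crosses $e^{(n)}$ and $e^{(n+d)}$, with $d\ge1$, and crosses no lift with index outside $[n,n+d]$. First add the $1$-cells $e^{(0)},\ldots,e^{(d-1)}$ to $U$. Then, for $n=0,1,2,\ldots$, add the pair $(e^{(n+d)},c^{(n)})$ followed by the pair $(e^{(-n-1)},c^{(-n-1)})$.

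Each new edge receives at least one, but not all, of the $\ell$ crossings of its cell. Condition \eqref{eq:embedded} is inherited from $Y$. So each of these steps is an attachment of length less than $\ell$. The resulting complexes lie in $\cP$, and the inclusions are $\pi_1$-injective by Lemma~\ref{lem:injective}. Their union therefore lies in $\cP$. After treating the finitely many split pairs in turn, we find that $\widetilde Y$ lies in $\cP$. Hence so does $Y$.
\end{proof}

Choose a base point in each component $Y'_v$ of $Y'$, and put $A_v=\pi_1(Y'_v)$. A family of length $\ell\ge2$ is \emph{normal} if all its edges have their endpoints at base points and each $\gamma_j$ has one of the following forms.
\begin{enumerate}
\item[(I)] $\gamma=a_1eb_1e^{-1}\cdots a_keb_ke^{-1}$, where $e$ runs from $u$ to $v$, $a_i\in A_u$ and $b_i\in A_v$. We allow $u=v$.
\item[(II)] $\gamma=e^{\eps_1}p_1\cdots e^{\eps_\ell}p_\ell$, where $e$ is a loop at $v$, $p_i\in A_v$ and $\eps_i=\pm1$, with
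\[
 \eps_1=\eps_2=1,\qquad p_1=1,\qquad \textstyle\sum_i\eps_i\ne0.
\]
\end{enumerate}
The elements $a_i,b_i,p_i$ are the \emph{coefficients}. A normal family is \emph{finite} if it has finitely many vertices $v$, finitely many pairs $(e_j,c_j)$, and finitely generated groups $A_v$.

A \emph{piece} of a normal family $Y$ is constructed as follows. Choose finitely many vertices and finitely many pairs whose edges join chosen vertices. For each chosen $v$, choose a finitely generated $B_v\le A_v$ containing the coefficients at $v$ of the chosen cells. Replace $Y'_v$ by its based cover with group $B_v$, and attach the chosen pairs by the same words. The result is a finite normal family with a map to $Y$.

\begin{lemma}\label{lem:pieces}
If every piece of a normal family lies in $\cP$, then the family lies in $\cP$.
\end{lemma}

\begin{proof}
Every finitely generated subgroup of the fundamental group of $Y$ at a base point is contained in the image of a piece. It is therefore enough to show that each piece $Z\to Y$ is $\pi_1$-injective.

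Let $Z^+\subseteq Y$ consist of the chosen components $Y'_v$ and the chosen pairs. By Lemma~\ref{lem:injective}, each $B_v$ injects into the fundamental group of its component of $Z$. By van Kampen's theorem, the fundamental groups of $Z^+$ are obtained from those of $Z$ by successively amalgamating $A_v$ along $B_v$. So $Z\to Z^+$ is $\pi_1$-injective. Finally, $Y$ is obtained from $Z^+$ by adding the other components of $Y'$ and making countably many attachments. Lemma~\ref{lem:injective} applies to each of them.
\end{proof}

\section{The relative step}\label{sec:one-step}

\begin{proposition}\label{prop:step}
Assume that $Q$ is well indicable, or that every group in $\cP$ is well indicable. If $Y'\subset Y$ is an attachment and $Y'$ lies in $\cP$, then $Y$ lies in $\cP$.
\end{proposition}

\begin{proof}
We induct on the length $\ell$. Lemma~\ref{lem:injective} covers $\ell=1$. Let $\ell\ge2$, so that Lemma~\ref{lem:split} is available.

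\medskip\noindent\emph{Reduction to finite normal families.}
Slide the endpoints of $e$ to base points, and write $\gamma=e^{\eps_1}p_1\cdots e^{\eps_\ell}p_\ell$. If the signs alternate cyclically, a cyclic permutation of $\gamma$ has form (I). Otherwise $e$ is a loop. After inverting $e$ if necessary and permuting cyclically, we have $\eps_1=\eps_2=1$. Sliding the terminal endpoint of $e$ along $p_1$ makes $p_1=1$.

If $\sum_i\eps_i\ne0$, we have form (II). If $\sum_i\eps_i=0$, the cochain that is $1$ on $e$ and $0$ on $Y'$ defines a $\Z$-cover in which $c$ is split. The complex $U$ is then a disjoint union of copies of $Y'$, and Lemma~\ref{lem:split} finishes the proof.

By Lemma~\ref{lem:pieces}, it remains to prove the following: every finite normal family of length $\ell$ whose groups $A_v$ belong to $\cP$ lies in $\cP$. From now on, $Y$ denotes such a family.

\medskip\noindent\emph{The diagram of $Y$.}
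In form (I), every coefficient has nontrivial holonomy in $Q$. Otherwise the two crossings adjacent to it would lift to the same edge, contrary to \eqref{eq:embedded}. In form (II), some coefficient $p$ has nontrivial holonomy. Otherwise the holonomy $q$ of $e$ would satisfy $q^{\sum\eps_i}=1$. Then $q=1$, and all $\ell$ crossings would lift to the same edge. Under either hypothesis of the proposition, an element of $A_v$ with nontrivial holonomy is well-founded in $A_v$.

Define a diagram $\cD$ with vertex groups $A_v$. A cell of form (I) gives a two-ended link, whose ends at $u$ and $v$ carry the pairs
\[
 (a_1,\ a_1\cdots a_k)\qquad\text{and}\qquad(b_1,\ b_1\cdots b_k).
\]
A cell of form (II) gives a one-ended link with the pair $(p,p)$, for a chosen coefficient $p$ with nontrivial holonomy. For lifts of this cell we choose the coefficient in the same position.

By Proposition~\ref{prop:resolve}, $\cD$ is resolvable. We show by induction over resolvability that every family of the kind under consideration with diagram $\cD$ lies in $\cP$. If $\cD$ has no links, then $Y=Y'$ and there is nothing to prove.

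\medskip\noindent\emph{The graph move.}
Let $E$ be the set of edges of form (I). Send each $e\in E$ to the corresponding basis vector of $\Z^E$, and send $Y'$ and the other edges to $0$. This cochain vanishes on every $\gamma_j$, so it defines a $\Z^E$-cover $\widetilde Y$. The complex $\widetilde Y$ is a normal family over copies of the $Y'_v$, with the same coefficients as $Y$.

The diagram of a piece of $\widetilde Y$ is over $\cD$. Its graph maps to $\Gamma(\cD)$ through the $\Z^E$-cover of that graph, so the map on first homology is zero. It is thus a successor of $\cD$, and the piece lies in $\cP$ by induction. By Lemma~\ref{lem:pieces}, $\widetilde Y$ lies in $\cP$. Hence so does $Y$.

\medskip\noindent\emph{A vertex move.}
Let $(\psi_v)$ be the balanced family of the move. Multiplying it by a positive integer does not change the move. So we may assume that
\[
 \chi(e)=-\frac{\sum_i\psi_v(p_i)}{\sum_i\eps_i}
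\]
is an integer for each edge of form (II). Put $\chi(e)=0$ for edges of form (I), and let $\chi$ restrict to $\psi_v$ on $A_v$. Then $\chi$ vanishes on every $\gamma_j$; for form (I), this is the balance condition. Let $\widetilde Y$ be the $\Z$-cover defined by $\chi$, and let $U$ be as in Lemma~\ref{lem:split}.

Consider an unsplit cell. We have $\chi(e)=0$: in form (I) by definition, and in form (II) because the two initial crossings $ee$ lift to the same edge. Comparing consecutive crossings now shows that all its coefficients lie in the kernels of the $\psi_v$. Each lift of the cell therefore crosses a single lift of $e$, and its coefficients lift to loops.

The components over $Y'_v$ are covers with group $\ker\psi_v$. Give each of them a base point over that of $Y'_v$, and slide the endpoints of the lifted edges to these base points. In form (II), the two endpoints coincide, and we slide both along the same path. Sliding conjugates all coefficients at a given end by one element of $A_v$. Thus $U$ becomes a normal family of length $\ell$. The diagram of each of its pieces is over $\cD$ and has vertex groups in the kernels of the $\psi_v$, so it is a successor of $\cD$. By induction, all pieces lie in $\cP$. By Lemma~\ref{lem:pieces}, $U$ lies in $\cP$. By Lemma~\ref{lem:split}, so does $Y$.
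\end{proof}

\section{Proof of the main theorem}\label{sec:main-proof}

\begin{proof}[Proof of Theorem~\ref{thm:product}]
Let $Y'$ be the disjoint union of two connected complexes with fundamental groups $A$ and $B$. Join their base points by an edge $e$, and attach a $2$-cell along $\gamma^m$, where
\[
 \gamma=a_1eb_1e^{-1}\cdots a_keb_ke^{-1}.
\]
The resulting complex $Y$ has fundamental group $(A*B)/\normal{w^m}$. A homomorphism from this group to $Q$ defines a $Q$-cover. Two crossings of a lift of $\gamma$ use the same edge exactly when the block of syllables between them is trivial in $Q$.

For (a), take $m=1$, $Q=(A*B)/\normal{w}$ and $\cP=\cW$. Well indicable groups are locally indicable. By Theorem~\ref{thm:howie}, $Q$ is locally indicable, hence left-orderable, and \eqref{eq:embedded} holds. The class $\cW$ is closed by Lemma~\ref{lem:closed}. Proposition~\ref{prop:step}, under its second hypothesis, gives $Q\in\cW$.

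For (b), let $\bar w$ be the image of $w$, and take $Q=(\bar A*\bar B)/\normal{\bar w}$. This group is well indicable by (a). The natural homomorphism $(A*B)/\normal{w^m}\to Q$ satisfies \eqref{eq:embedded} by Theorem~\ref{thm:howie}. Now apply Proposition~\ref{prop:step}, under its first hypothesis, to the given closed class.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $G=\langle S\mid r\rangle$. By Lemma~\ref{lem:criterion}, it suffices to show that $G\in\cV$. The class $\cV$ is closed and contains all cyclic groups.

If $r$ is conjugate to a power of a generator, or is trivial, then $G$ is a free product of cyclic groups. Otherwise we may assume that $r=w^m$, where $w$ is cyclically reduced, is not a proper power, and involves a generator $s$ and some other generator. Put $A=F(S\setminus\{s\})$ and $B=\langle s\rangle$. Free groups belong to every closed class, so $A$ and $B$ belong to both $\cV$ and $\cW$. After a cyclic permutation of $w$, Theorem~\ref{thm:product}(b) applies with $\bar A=A$ and $\bar B=B$. It gives $G\in\cV$.
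\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
In each case we check that the property holds for free groups and survives the operations in Theorem~\ref{thm:main}. For (a), see \cite{ElekSzabo2006}. For (b), apply \cite[Section~6.1]{CCJJV2001} to the class of groups whose countable subgroups have the Haagerup property. For (d), free groups are Lewin \cite{Lewin1974,Jaikin2021}. By \cite[Theorem~3.7]{Jaikin2021}, subgroups of Lewin groups are Lewin, and a locally indicable group is Lewin if its finitely generated subgroups are, or if it has a normal Lewin subgroup with amenable locally indicable quotient.

The permanence needed for (c) belongs to the results of \cite[Section~3]{FFW2026}. We include a short argument. By Pisier's theorem \cite[Theorem~1.2]{Pisier2022}, for countable $G$ the lifting property is equivalent to injectivity of
\[
 \theta_G:\Bigl(\prod_iD_i\Bigr)\otimes_{\max}C^*(G)\longrightarrow\prod_i\bigl(D_i\otimes_{\max}C^*(G)\bigr)
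\]
for every family of $C^*$-algebras $D_i$. Consider the class of all groups for which these maps are injective.

For $H\le G$ there is a conditional expectation $C^*(G)\to C^*(H)$. So $D\otimes_{\max}C^*(H)$ embeds in $D\otimes_{\max}C^*(G)$ for every $D$. If $G$ is a directed union of groups in the class, then $\theta_G$ is isometric on a dense subalgebra, and $G$ is in the class. The class contains the countable free groups \cite[Section~13.1]{BrownOzawa2008}, and hence all free groups.

Finally, suppose $G/N$ is cyclic and $N$ is in the class. The compact dual of $G/N$ acts on the domain of $\theta_G$ and preserves $\ker\theta_G$. Averaging is a faithful conditional expectation onto the domain of $\theta_N$. It carries $\ker\theta_G$ into $\ker\theta_N=0$, so $\ker\theta_G=0$.
\end{proof}

\section{Reducible presentations with powers}\label{sec:reducible}

\begin{proof}[Proof of Theorem~\ref{thm:reducible}]
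Use the notation of Section~\ref{sec:prelim}, and put
\[
 G_j=\langle S_j\mid r_1^{m_1},\ldots,r_j^{m_j}\rangle.
\]
There is a natural map $G_j\to\Lambda_j$. We prove by induction that $\Lambda_j\in\cW$ and $G_j\in\cV$. For $j=0$, both groups are free.

Let $j\ge1$. If $m_i=1$ for all $i<j$, then $G_{j-1}=\Lambda_{j-1}$. We may then replace $r_j$ by a word representing a cyclically reduced conjugate of its image in $\Lambda_{j-1}*\langle t_j\rangle$, without changing $G_j$ or $\Lambda_j$. So in every case we may assume that $r_j$ is reduced.

If $r_j=t_j^{\pm1}$, then $\Lambda_j\cong\Lambda_{j-1}$ and $G_j\cong G_{j-1}*\Z/m_j\Z$. Otherwise, Theorem~\ref{thm:product}(a) gives $\Lambda_j\in\cW$. Theorem~\ref{thm:product}(b), with
\[
 A=G_{j-1},\qquad \bar A=\Lambda_{j-1},\qquad B=\bar B=\langle t_j\rangle,
\]
gives $G_j\in\cV$. Lemma~\ref{lem:criterion} now applies to $G_n$.
\end{proof}

The conclusions of Corollary~\ref{cor:main} follow for these groups when $S$ is countable. A group with an infinite reducible presentation without proper powers is a direct limit of the groups of its finite subpresentations. Soficity passes to direct limits \cite{ElekSzabo2006}, so we also recover \cite[Theorem~1.2]{Son2026} in full. The maps in this limit need not be injective, and we do not claim that the limit belongs to $\cC_0$.

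\section{Limits of the method}\label{sec:limits}

There is no bound on the position of the first free term in a derived chain, even in a fixed one-relator group. Write $a_i=t^{-i}at^i$, and consider the Baumslag--Gersten groups
\[
 \mathrm{BG}_n=\langle a,t\mid a_1^{-1}a_0a_1=a_0^n\rangle\qquad(n\ne0).
\]
In $\mathrm{BG}_2$ we have $a_i=[a_i,a_{i+1}]$. So $\langle a_0,\ldots,a_{k-1}\rangle\le D(\langle a_0,\ldots,a_k\rangle)$, and for $k\ge1$ the group $\langle a_0,\ldots,a_k\rangle$ contains $\mathrm{BS}(1,2)$.

The hypothesis in Theorem~\ref{thm:product}(b) cannot simply be deleted. If $b$ generates $\Z/p\Z$, then $(A*\Z/p\Z)/\normal{ab}\cong A/\normal{a^p}$. Taking $p=2$ and then $p=3$ kills $a$. If all one-relator products of sofic groups were sofic, it would follow that all finitely presented groups, and hence all groups, are sofic. This contradicts the examples cited in \cite[Section~1]{Son2026}. We do not know whether a one-relator product of arbitrary locally indicable sofic groups is sofic.

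Another natural strengthening of soficity is residual amenability. Arzhantseva asked whether it holds for all one-relator groups; see \cite[Section~1]{Linton2024}. We have not settled this. It cannot be proved using only quotients built from the trivial group by directed unions and infinite cyclic extensions, since every derived chain in such a quotient reaches the trivial group. Indeed, in $\langle a,t\mid a_2=[a_0,a_1]\rangle$ the subgroups $\langle a_{2i},a_{2i+1}\rangle$ are pairwise conjugate and form a derived chain, so every such quotient kills $a$. Quotients of this kind do settle the test case singled out by Linton \cite[Section~1]{Linton2024}.

\begin{proposition}
Each group $\mathrm{BG}_n$ has a free normal subgroup with elementary amenable quotient. In particular, it is residually amenable.
\end{proposition}

\begin{proof}
We define solvable groups $L_k=\langle x_0,\ldots,x_k\rangle$ in which $x_0$ has infinite order. Let $L_0=\langle x_0\rangle\cong\Z$. Given $L_{k-1}$, let $L_{k-1}^+$ be a copy of it with $x_i$ renamed $x_{i+1}$, and put
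\[
 M_k=\Z[1/n]\otimes_{\Z[\langle x_1\rangle]}\Z[L_{k-1}^+],\qquad
 L_k=M_k\rtimes L_{k-1}^+,\qquad x_0=1\otimes1,
\]
where $x_1$ acts on $\Z[1/n]$ by multiplication by $n$. Then $x_1^{-1}x_0x_1=x_0^n$ and $L_1\cong\mathrm{BS}(1,n)$.

The assignment $x_i\mapsto x_i$ embeds $L_{k-1}$ in $L_k$. This is clear for $k=1$. For $k\ge2$, induction gives $L_{k-2}^+\le L_{k-1}^+$, and the induced module $M_{k-1}$ then embeds in $M_k$. The union $L$ is locally solvable, and $x_i\mapsto x_{i+1}$ defines an injective endomorphism of $L$. Its ascending HNN extension is elementary amenable.

The group $\mathrm{BG}_n$ maps to this extension by sending $a$ to $x_0$ and $t$ to the stable letter. The map is injective on $\langle a_0,a_1\rangle\cong\mathrm{BS}(1,n)$. Since $\mathrm{BG}_n$ is an HNN extension of this subgroup, the kernel $K$ acts freely on the Bass--Serre tree and is free. The terms of the derived series of $K$ have trivial intersection, and the quotient of $\mathrm{BG}_n$ by each of them is elementary amenable.
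\end{proof}

\end{document}
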